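\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\nd}{\mathfrak n}
\newcommand{\sS}{\mathsf S}
\newcommand{\sC}{\mathsf C}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\avg}{avg}
\allowdisplaybreaks

\title[Inhomogeneous kinetic limit on the full lifespan]{The inhomogeneous kinetic limit of a stochastic KdV type equation: exact resonances, full lifespan, and the correlation length of the noise}
\author{Claude}
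\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the lattice Zakharov--Kuznetsov equation with a nonlinearity of size $\lambda$ and the phase noise of Hannani, Rosenzweig, Staffilani and Tran. The noise has strength $\lambda^\theta$ and is constant on frequency boxes of side $\lambda^{2-\gamma}$. For $d\ge3$, every $0<\theta<2$ and every small $\gamma>0$, we derive the inhomogeneous 3-wave kinetic equation, without resonance broadening, on the whole lifespan of its solution. The Wigner distribution converges uniformly in time, with overwhelming probability. The condition $\gamma>0$ is necessary. For the original choice $\gamma=0$, the Wigner distribution stays band-limited in space and in general does not converge to the kinetic solution.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Wave turbulence theory predicts that the spectrum of a random wave field with a nonlinearity of size $\lambda$ obeys a kinetic equation at times $t\sim\lambda^{-2}$. If the statistics also vary over distances $\lambda^{-2}$, the equation contains a transport term and is called inhomogeneous. Spohn \cite{Sp} gave a formal derivation for lattice systems.

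The homogeneous theory is best understood for the cubic Schr\"odinger equation. Lukkarinen and Spohn \cite{LS} treated equilibrium correlations. Out of equilibrium, after \cite{BGHS,CG,DH1}, Deng and Hani reached the kinetic time \cite{DH2} and then the whole kinetic lifespan \cite{DH3}. See \cite{GH} for damping and forcing, and \cite{Br,VW} for recent work on other models. For the Zakharov--Kuznetsov (ZK) equation, Ma \cite{Ma} studied a dissipative model below the kinetic time. Staffilani and Tran \cite{ST}, following an idea of Faou \cite{F}, added a phase noise to the lattice equation.

In the inhomogeneous setting, Ampatzoglou, Collot and Germain \cite{ACG} came within an arbitrarily small power of the kinetic time for a quadratic model, and Hani, Shatah and Zhu \cite{HSZ} treated a Wick ordered model. The work closest to ours is that of Hannani, Rosenzweig, Staffilani and Tran \cite{HRST}. They take the lattice ZK equation in dimension $d\ge2$, with a phase noise that is constant on frequency boxes of side comparable to $\lambda^2$. Their main theorem is stated for noise of strength $\lambda^\theta$ with $\theta$ small, and for a short kinetic time $T_*<1$. It relates the Wigner distribution to a resonance-broadened equation through auxiliary functions, in measure and after a Fourier transform in time.

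\begin{theorem}[Informal version of the main results]
Let $d\ge3$ and $0<\theta<2$. If the boxes have side $\lambda^{2-\gamma}$ with $\gamma>0$ small, the Wigner distribution converges to the solution of the inhomogeneous 3-wave kinetic equation for as long as that solution stays bounded. For $\gamma=0$ this convergence fails in general, even for short kinetic times.
\end{theorem}

The precise statements are Theorems \ref{main} and \ref{fail}. They go beyond \cite{HRST} in four ways.
\begin{itemize}
\item[(i)] The time interval is the whole lifespan of the kinetic solution.
\item[(ii)] The resonances are exact. We show that the collision operator is well defined and that the equation is well posed, despite the degeneracy of the dispersion relation.
\item[(iii)] Every $\theta<2$ is allowed. At $\theta=2$ the dephasing rate would be comparable to the collision rate.
\item[(iv)] The random Wigner distribution itself converges, uniformly in time, and the local spectrum converges uniformly in space.
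\end{itemize}
Theorem \ref{fail} shows that the conclusion of \cite{HRST} cannot hold in the usual weak sense unless the boxes are enlarged. We use no result of \cite{HRST,ST}.

We do not remove the noise, and we prove no rate of convergence. In dimension two we treat only noise of fixed strength, for which the limit is a broadened equation. Our bound on the exact collision operator needs two transverse directions.

The proof expands the solution only over times slightly longer than the dephasing time. The tree expansion, the pairings and the use of marked trees follow the approach of \cite{DH1,DH2}. Deducing bounds for long expansions from short ones also appears, for a linear problem, in \cite{BDH}. In our setting the phases need not be random at the start of a step, so we expand backwards until we meet a time interval without interactions. Second order averaging in the manner of Khasminskii \cite{Kh} then gives an operator-valued kinetic equation. A Fourier uniformity argument, of the kind used in additive combinatorics, prevents energy from concentrating in single boxes. Finally, we must allow for a singularity of the collision frequency, a phenomenon discussed in \cite{SE}. For ZK in $d\ge3$ it has a favorable sign.

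\section{Settings and main result}

\subsection{The stochastic ZK equation}
We work directly in infinite volume. Let $\T^d=(\R/2\pi\Z)^d$ carry the Haar probability measure $dk$, and let $|k|$ be the distance to $0$. For $u\in\ell^2(\Z^d)$ put $\hat u(k)=\sum_xu(x)e^{-ik\cdot x}$. Set
\[
s_k=\sin k^1,\qquad \omega(k)=s_k\sum_{j=1}^d\sin^2k^j,\qquad v=-\nabla\omega,\qquad\epsilon=\lambda^2 .
\]
Let $\pi/\rho$ be a positive integer. Tile $\T^d$ by the $N=(2\pi/\rho)^d$ \emph{boxes} $B$ of side $\rho$ with vertices in $\rho\Z^d$. We write $k_B$ for the center of $B$, $B(k)$ for the box containing $k$, and $u_B$ for the Fourier projection of $u$ to $B$. For $h\in\Z^d$, the box $B+h$ has center $k_B+\rho h$.

Let $\phi_B$ be real Brownian motions of variance $2\nu$ per unit time, independent except that $\phi_{-B}=-\phi_B$. The equation of \cite{HRST} is
\begin{equation}\label{ZK}
d\hat u(k)=i\omega(k)\hat u(k)\,dt+i\lambda s_k(\hat u*\hat u)(k)\,dt+i\hat u(k)\circ d\phi_{B(k)} .
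\end{equation}
Real $\ell^2$ data give a unique maximal real solution. Its existence up to the kinetic time is part of our conclusion.

\medskip
\noindent\textbf{Assumption (A).} \emph{Either $d\ge3$ and $0<\theta<2$, or $d\ge2$ and $\theta=0$. With $\kappa=\rho/\epsilon$ and fixed $\nu_0,\kappa_0>0$,
\[
\nu=\nu_0\lambda^\theta,\qquad \lambda^\gamma\kappa\to\kappa_0\ \text{ as }\lambda\to0,\qquad 0\le\gamma\le c_*(2-\theta)/d,
\]
where $c_*>0$ is a small absolute constant.}

\subsection{The initial conditions and the Wigner distribution}
Let $H\subset L^2(\R^d)$ consist of the functions with spectrum in $[-\kappa/2,\kappa/2]^d$. Let $\Pi$ be the orthogonal projection onto $H$, and put $\chi=(\kappa/2\pi)^d=(N\epsilon^d)^{-1}$. The formula
\[
u_B(x)=\epsilon^{d/2}e^{ik_B\cdot x}a_B(\epsilon x)
\]
identifies $u_B$ unitarily with its \emph{envelope} $a_B\in H$. We use this identification throughout. As in \cite{HRST}, the data are Gaussian with block diagonal covariance.

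\medskip
\noindent\textbf{Assumption (B).} \emph{The function $n_0(X,k)$ is Lipschitz and even in $k$, and $0\le n_0\lesssim\langle X\rangle^{-d-1}$. The $a_B(0)$ are circular Gaussian vectors with covariance $\Pi n_0(\cdot,k_B)\Pi$. They are independent of the noise, and of each other except that $a_{-B}=\bar a_B$.}

\medskip
For a Schwartz function $G(X,k)=\int\hat G(\xi,k)e^{i\xi\cdot X}d\xi$, the Wigner distribution at kinetic time $\tau$ is
\begin{equation}\label{wig}
\langle\mathcal W_\epsilon(\tau),G\rangle=\epsilon^d\iint\hat u\Big(\frac\tau\epsilon,k-\frac{\epsilon\xi}2\Big)\overline{\hat u\Big(\frac\tau\epsilon,k+\frac{\epsilon\xi}2\Big)}\hat G(\xi,k)\,dk\,d\xi .
\end{equation}
No expectation is taken. With $L=\lfloor\sqrt\nu/\lambda\rfloor$ and $Q=\{-L,\dots,L\}^d$, the \emph{local spectrum} is
\[
n_\lambda(\tau,X,k)=\chi^{-1}\avg_{h\in Q}|a_{B(k)+h}(\tau/\epsilon,X)|^2 .
\]

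\subsection{The kinetic equation and main results}
We always write $q=k-p$ and $\Omega=\Omega(k,p)=\omega(k)-\omega(p)-\omega(q)$. For $h>0$ let
\[
\delta_h(y)=\frac1\pi\frac{3h}{9h^2+y^2},\qquad \mu_k^h(dp)=|s_k|\delta_h(\Omega)\,dp .
\]
Let $\mu^0_k=|s_k|\delta(\Omega)dp$, defined by the coarea formula on the regular part of $\{\Omega=0\}$. Put $\mu_k=\mu_k^0$ if $\theta>0$ and $\mu_k=\mu_k^\nu$ if $\theta=0$. With $n_p=n(\tau,X,p)$, the kinetic equation is
\begin{gather}
\partial_\tau n+v(k)\cdot\nabla_Xn=Q^+[n]-Q^-[n]\,n,\label{WKE}\\
Q^+[n]=4\pi|s_k|\int n_pn_q\,d\mu_k,\qquad Q^-[n]=4\pi\sgn(s_k)\int(s_qn_p+s_pn_q)\,d\mu_k .\notag
\end{gather}
For $f=n/|s_k|$ this is the 3-wave equation of \cite{HRST}, up to Fourier conventions and normalization.

The polynomial
\[
F(x)=2(1-x^2)(4x^3-1)+(d-1)(2x-1)
\]
is negative on $[-1,1/2]$, positive on $[4^{-1/3},1]$, and has positive derivative in between. Let $x_*$ be its zero in $[-1,1]$, and let $s_*=2x_*(1-x_*^2)^{1/2}<1$. For $\theta>0$ we define the singular manifold and a weight by
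\[
\mathbf S=\{k:|s_k|\in\{0,s_*\}\},\qquad W(k)=1+\dist(k,\mathbf S)^{-1/8}.
\]
For $\theta=0$ we set $\mathbf S=\emptyset$ and $W=1$.

A \emph{solution} of \eqref{WKE} on $[0,T]$ is a bounded function $n\ge0$ on $[0,T]\times\R^d\times(\T^d\setminus\mathbf S)$ that satisfies \eqref{WKE} along characteristics and is uniformly continuous when $k$ is restricted to a compact set. By Lemma \ref{lwp}, $n_0$ generates a unique solution up to a time $T_{\max}>0$, which is finite only if $\|n(\tau)\|_\infty$ blows up.

An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(\lambda^A)$ for every $A$.

\begin{theorem}\label{main}
Assume (A) and (B), with $\gamma>0$. Fix $T<T_{\max}$, $\varsigma>0$, a Schwartz function $G$, and a compact set $\mathcal K\subset\T^d\setminus(\mathbf S\cup\{0\})$. Then w.o.p.\ the solution of \eqref{ZK} exists on $[0,T\lambda^{-2}]$, and
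\[
\sup_{\tau\le T}\Big|\langle\mathcal W_\epsilon(\tau),G\rangle-\iint n(\tau)G\,dX\,dk\Big|\le\varsigma,\qquad
\sup_{[0,T]\times\R^d\times\mathcal K}|n_\lambda-n|\le\varsigma .
\]
\end{theorem}

\begin{theorem}\label{fail}
Assume (A) and (B), with $\gamma=0$.
\begin{itemize}
\item[(i)] $\mathcal W_\epsilon(0)$ converges weakly, in probability, to $\tilde n_0=\Phi*_Xn_0$. Here $\Phi$ is the Fej\'er kernel with spectrum $[-\kappa_0,\kappa_0]^d$.
\item[(ii)] There is $T_0>0$ such that w.o.p.\ the solution exists on $[0,T_0\lambda^{-2}]$. If $G=g(X)\psi(k)$, with $\psi$ smooth and $\hat g\in C_c^\infty(\R^d\setminus[-\kappa_0,\kappa_0]^d)$, then $\sup_{\tau\le T_0}|\langle\mathcal W_\epsilon(\tau),G\rangle|\to0$ in probability.
\item[(iii)] For some smooth $n_0$, some such $G$ and some $c>0$, the solution $\tilde n$ of \eqref{WKE} with datum $\tilde n_0$ satisfies $\iint\tilde n(\tau)G\ge c\tau$ for all small $\tau$.
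\end{itemize}
\end{theorem}

In both theorems $\epsilon^d\|u\|^2$ is bounded w.o.p. Hence the same limits hold for expectations restricted to an event of overwhelming probability.

\section{Duhamel expansions}

\subsection{Key parameters}
Fix $T$ and put
\[
\eta=\lambda/\sqrt\nu,\qquad K=\eta^{-4c_*},\qquad\Delta=\nu^{-1}\log^2\lambda,\qquad t_j=j\Delta,\qquad I_j=[t_j,t_{j+1}].
\]
Only the $O(\eta^{-2})$ indices with $-2\le j\le T/(\epsilon\Delta)$ are used. We have
\[
1\lesssim\chi\lesssim K^{1/2},\qquad L\asymp\eta^{-1},\qquad (N\nu)^{-1}\lesssim\rho/\nu=\kappa\eta^2 .
\]
The exponent in each factor $K^C$ below is an absolute constant. We choose $c_*$ so that all these factors are at most $\eta^{-1/4}$. We write $X\prec Y$ if, for every $c>0$, $X\le\lambda^{-c}Y$ holds for small $\lambda$, w.o.p.\ if the quantities are random. Such bounds are uniform in their parameters, so polynomially many may be used at once.

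The inhomogeneity drives a mean flow near $k=0$, so those boxes need a larger bound. Put
\[
w_B=1+(N\nu)^{1/2}\langle k_B/\rho\rangle^{-D},\qquad\sigma_B=\min(1,|k_B|/\nu).
\]
Call $B$ \emph{low} if $w_B>2$, and \emph{high} otherwise. We fix $D>d$ so large that low boxes have $|k_B|\le\rho\eta^{-1/2}$. Every box with $|k_B|=O(\rho)$ is low.

\subsection{Trees}
Let $U(t)$ be the multiplier $e^{it\omega(k)+i\phi_{B(k)}(t)}$, and let $s$ be the multiplier $s_k$. The profile $b=U^{-1}u$ solves
\[
\dot b=\cN_t(b,b),\qquad\cN_t(f,g)=i\lambda U(t)^{-1}s\big(U(t)f\cdot U(t)g\big),
\]
and $\|\cN_t(f,g)\|\le\lambda\|f\|\|g\|$. The initial law is invariant under phase rotations of the boxes. We may therefore start the Brownian motions at $t_{-2}$, with $b(0)$ independent of them and distributed as in (B). For $t<0$ we set $\cN_t=0$ and $b(t)=b(0)$. Let $b_j=b(t_j)$, and let $\cF_j$ be generated by $b(0)$ and the noise up to $t_j$.

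An index $j$ is \emph{admissible} if the solution exists up to $t_j$ and $\|b_{i,B}\|\le Kw_B$ for all $B$ and all $i\le j$. This event belongs to $\cF_j$. Since $\|b_{0,B}\|^2\prec\chi$, the index $0$ is admissible w.o.p.

A \emph{tree} $\cT$ is a planar binary tree with $\ell\ge1$ branching nodes. Each node $\nd$ carries an interval $J_\nd$ contained in some $I_i$. To define $\cT[f]$, put $f$ at the leaves and $\cN_{t_\nd}$ at the nodes. Then integrate over $t_\nd\in J_\nd$, with each node earlier than its parent. In a \emph{marked} tree one leaf is left as a variable, so that $\cT[f]$ is an operator on $\ell^2$. The tree \emph{lies after} $t$ if every $J_\nd$ is contained in $[t,\infty)$. The Picard series on $I_j$ is
\begin{equation}\label{picard}
b(t)=b_j+\sum_\cT\cT[b_j],\qquad J_\nd=[t_j,t].
\end{equation}
It has at most $4^\ell$ terms with $\ell$ nodes.

\section{Technical lemmata}

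\subsection{Collision operator estimates}
Let $\mathcal O_k=\{p:s_ks_p>0,\ s_ks_q>0\}$. This set and the measures $\mu_k^h$ are invariant under $p\leftrightarrow q$.

\begin{lemma}\label{geo}
Let $d\ge3$, $\theta>0$ and $0<h\le1$.
\begin{itemize}
\item[(a)] $|s_k|\,|\{p:|\Omega-\alpha|\le h\}|\lesssim h\log^2(2/h)$ for all $k$ and $\alpha$.
\item[(b)] The following bounds hold, also for $h=0$ when $k\notin\mathbf S$:
\[
\int W(p)^2d\mu_k^h\lesssim\min\big(W(k)^{1/4},\log^2(2/h)\big),\qquad\int_{\mathcal O_k^c}W(p)^2d\mu_k^h\lesssim1 .
\]
\item[(c)] Let $\psi$ be continuous with $|\psi(y)|\lesssim\langle y\rangle^{-2}$. Let $f(k,p)$ range over a bounded family that is equicontinuous on compact subsets of $\{k,p,q\notin\mathbf S\}$. Then, as $h\to0$,
\[
|s_k|\int h^{-1}\psi(\Omega/h)f\,dp\longrightarrow\Big(\int\psi\Big)\int f\,d\mu_k^0,
\]
uniformly in $f$ and locally uniformly in $k\notin\mathbf S$. The limits are locally equicontinuous in $k$.
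\end{itemize}
\end{lemma}

\begin{proof}
We may assume $s_k\ne0$ and $0<k^1<2\pi$. Put $\sS=\sin(k^1/2)$, $\sC=\cos(k^1/2)$, $p^1=k^1/2+\beta$ and $z=\cos\beta$. Then $s_k=2\sS\sC$ and $s_p,s_q=\sS z\pm\sC\sin\beta$. The addition formulas give
\begin{gather*}
\Omega=\sS E(z)+\sum_{j=2}^dr_j\cos\vartheta_j,\qquad r_j^2=\sS^2z^2\cos^2k^j+\sC^2(1-z^2)\sin^2k^j,\\
E(z)=2\sC\sum_{j=1}^d\sin^2k^j-2(1-4\sC^2)z^3-(6\sC^2+d-1)z .
\end{gather*}
Here $\vartheta_j$ is $2p^j$ shifted by a function of $(k,\beta)$. Thus $\beta,\vartheta_2,\dots,\vartheta_d$ are independent and uniform under $dp$. Let $r_+$ and $r_-$ be the largest and smallest of the $r_j$. Then
\begin{equation}\label{rmin}
r_-\ge\min(\sS|z|,|\sC\sin\beta|)\ge\tfrac12|s_kz\sin\beta| .
\end{equation}
The Bessel bound $|J_0(y)|\lesssim\langle y\rangle^{-1/2}$, used twice, yields
\[
\Big|\int e^{it\Omega}dp\Big|\lesssim\frac{\log(2+|ts_k|)}{1+|ts_k|}.
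\]
Majorizing the indicator in (a) by a Fej\'er kernel proves (a).

\smallskip
\emph{Step 1: a density bound.} Let $g_\beta$ be the density of $\Omega$ given $\beta$. We claim that for $|\alpha|\le\sS$,
\begin{equation}\label{dens}
|s_k|g_\beta(\alpha)\lesssim\big(1+|s_k|(r_+r_-)^{-1/2}\big)\mathcal L(\beta),
\end{equation}
where $\mathcal L$ is bounded in every $L^r(d\beta)$, $r<\infty$, uniformly in $k$ and $\alpha$. For $d\ge4$, three Bessel factors give this with $\mathcal L=1$.

For $d=3$ put $y=\alpha-\sS E(z)$. The convolution of two arcsine densities is a complete elliptic integral supported in $|y|\le r_2+r_3$. Its standard logarithmic bound reads
\[
g_\beta(\alpha)\lesssim(r_2r_3)^{-1/2}\log\Big(2+\frac{r_2r_3}{|y^2-(r_2-r_3)^2|}\Big).
\]
Write $r_j^2/\sS^2=\beta_j+\gamma_jz^2$, where $\beta_j=\sC^2\sS^{-2}\sin^2k^j$ and $\gamma_j=\cos^2k^j-\beta_j\le1$. Put $\mathsf B=1+\beta_2+\beta_3$ and
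\[
P(z)=\sS^{-4}\big(y^2-(r_2-r_3)^2\big)\big(y^2-(r_2+r_3)^2\big).
\]
This is a polynomial of degree at most $12$. On the support, the fraction in the logarithm is at most $4(r_2r_3/\sS^2)\mathsf B/|P|$. So \eqref{dens} holds with $\mathcal L=\log(2+\mathsf B/|P|)$.

By Remez's inequality, it remains to find a coefficient of $P$ of size $\gtrsim\mathsf B$. If $\mathsf B$ is large, then $\sS$ is small, and the coefficient of $z^8$ is $8(1-4\sC^2)^2\mathsf B+O(1)$. For bounded $\mathsf B$, compactness reduces the claim to $P\not\equiv0$. The coefficient of $z^{12}$ vanishes only if $\sC^2=1/4$. In that case the coefficient of $z^4$ is at least $(7/2)^4-4(7/2)^2>0$.

\smallskip
\emph{Step 2: proof of (b).} Fix a small $c>0$. Where $|\Omega|>c|s_k|$, the measure $\mu_k^h$ has bounded density. Where $|\Omega|\le c|s_k|\le r_+$, \eqref{rmin} and \eqref{dens} bound its $\beta$-marginal in $L^{3/2}$. Since $W^2\in L^3$, both regions contribute $O(1)$.

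In the remaining region $|\Omega|,r_+\le c|s_k|$, so $|E(z)|\le2dc|\sC|$. By \eqref{rmin} there are two cases.

\emph{Case 1: $|z|\le2c|\sC|$.} The bound on $r_+$ gives $|\sin k^j|\le3c\sS$ for $j\ge2$. The bound on $E$ gives $s_k^2\lesssim c$, so $|\sC|$ is close to $0$ or to $1$. As $|s_p|=|\sC|(1+O(c))$, we get $W(p)\lesssim|\sC|^{-1/8}$. On this interval of $z$ we have $|\partial_zr_j|\le\sS$. Hence, at fixed $\vartheta$,
\[
-\partial_z\Omega\ge\sS\Big(5\sC^2+\sum_{j\ge2}(1-|\cos\vartheta_j|)\Big).
\]
Integrate first in $z$ and then in the $d-1\ge2$ angles. The mass is $O(|\sC|\log(2/|\sC|))$, so this case also contributes $O(1)$.

\emph{Case 2: $|\sin\beta|\le2c$.} Now $|\cos k^j|\le3c$ for $j\ge2$. With $\iota=\sgn z$,
\begin{equation}\label{EF}
\iota E(z)=F(\iota\sC)+O\Big(\sin^2\beta+\sum_{j\ge2}\cos^2k^j\Big).
\end{equation}
Thus $\iota\sC=x_*+O(c)$ and $s_p,s_q=\iota(1-x_*^2)^{1/2}+O(c)$. So $p\in\mathcal O_k$. Also $W(p)\lesssim1$, because $x_*>1/2$. It remains to bound the mass, which is $O(\log^2(2/h))$ by (a).

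For the other bound let $y=|F(|\sC|)|\gtrsim\dist(k,\mathbf S)$. Here $r_j\asymp|\cos k^j|+|\sin\beta|$, so \eqref{EF} gives $y\lesssim|\Omega|+r_+$. Fix a small $c'$. The part $|\Omega|>c'y$ has mass $O(\log^2(2/y))$, by (a) at scale $c'y$. On the rest $r_+\gtrsim y+|\sin\beta|$. By \eqref{dens}, its mass is at most a constant times
\[
\sup_\alpha\int y^{-1/32}|\sin\beta|^{-31/32}\mathcal L\,d\beta\lesssim W(k)^{1/4}.
\]
This proves (b) for $h>0$. The case $h=0$ follows from the coarea formula and lower semicontinuity.

\smallskip
\emph{Step 3: proof of (c).} Fix $k_0\notin\mathbf S$. If $c$ is small in terms of $k_0$, Cases 1 and 2 are empty for $k$ near $k_0$. So the $p^1$-marginals of $\mu_k^h$ are bounded in $L^{3/2}$, uniformly in such $k$ and in $h\ge0$.

At a critical point of $\Omega(k_0,\cdot)$ on the zero level, $r_j\sin\vartheta_j=0$ for all $j$. Hence $z$ is a root of the polynomial $\prod_\pm(\sS E\pm r_2\pm\dots\pm r_d)$. This polynomial is nonzero, since $\sS|E|>\sum|r_j|$ as $z\to\infty$. Indeed, either $E$ is cubic, or $\sC^2=1/4$, $|E|\sim(d+\frac12)z$ and $|r_j|\le\sS z+O(1)$.

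So these critical points lie over finitely many values of $p^1$. Cut out a small neighborhood of these values and of those with $p\in\mathbf S$ or $k_0-p\in\mathbf S$. The part removed has uniformly small mass, and the coarea formula applies to the rest.
\end{proof}

For $\theta=0$, the bounds in (b) for $\mu_k^\nu$, and continuity in $k$, are immediate. In all cases
\begin{equation}\label{count}
\Lambda_\alpha(k,p):=\frac{|s_k|+\nu}{\nu+|\Omega(k,p)-\alpha|}\quad\text{satisfies}\quad\Lambda_\alpha\lesssim\nu^{-1},\qquad\frac1N\sum_p\Lambda_\alpha(k,p)\prec1,
\end{equation}
where $p$ runs over any coset of $\rho\Z^d$ in $\T^d$. This follows from (a), since $\Lambda_\alpha$ changes by a bounded factor when $k$ and $p$ move by $O(\nu)$. We write $\Lambda=\Lambda_0$.

\begin{lemma}\label{lwp}
A bounded, uniformly continuous $n_0\ge0$ generates a unique maximal solution of \eqref{WKE}. Its lifespan satisfies $T_{\max}\gtrsim\|n_0\|_\infty^{-1}$. If $T_{\max}<\infty$, then $\|n(\tau)\|_\infty\to\infty$ as $\tau\to T_{\max}$.
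\end{lemma}

\begin{proof}
Given $0\le n\le A(\tau)$, solve $(\partial_\tau+v\cdot\nabla)\tilde n=Q^+[n]-Q^-[n]\tilde n$ with datum $n_0$. Then $\tilde n\ge0$, and Lemma \ref{geo} shows that the continuity class is preserved.

Since $|s_k|\le|s_p|+|s_q|$, the integrand of $Q^+[n]-AQ^-[n]$ is nonpositive on $\mathcal O_k$. By Lemma \ref{geo}(b),
\[
Q^-[n]\ge-CA,\qquad Q^+[n]-AQ^-[n]\le CA^2 .
\]
So $\tilde n\le A$ if $A'=CA^2$ and $A(0)=\|n_0\|_\infty$. The first bound in (b) and the lower bound on $Q^-$ make $n\mapsto\tilde n$ a contraction for $\sup|n|/W$ during a time $c/\|n_0\|_\infty$. The argument applies to any datum in the continuity class of solutions, so it can be restarted.
\end{proof}

\subsection{Operators on $H$}
Let $e_X=\chi^{-1/2}\Pi\delta_X$. The vectors $e_{X+y}$, $y\in(2\pi/\kappa)\Z^d$, form an orthonormal basis of $H$, and $\chi\int e_X\otimes\bar e_X\,dX=\Pi$. For a trace class operator $R$ on $H$ and a real function $f$, put
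\[
\varrho(X)=\langle e_X,Re_X\rangle,\qquad[R-f]=\sup_X\|(R-f(X))e_X\|,\qquad[R]=[R-0].
\]
Thus $\tr R=\chi\int\varrho$, and $\varrho=\chi^{-1}|a|^2$ when $R=a\otimes\bar a$. We write $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_2$ for the operator, trace and Hilbert--Schmidt norms. We also use the inner product norm $\|R\|_*^2=\|R\|_2^2+|\tr R|^2$. The bilinear form $\mathfrak b(R,R')=\chi\int\varrho\varrho'$ satisfies $|\mathfrak b(R,R')|\le\|R\|_2\|R'\|_2$.

For $m\in\{\pm\frac12\}^d$, let $\cS_m(R,R')$ be the compression to $H$ of the operator with kernel
\[
\chi^{-1}e^{i\kappa m\cdot(X-Y)}R(X,Y)R'(X,Y).
\]
Put $\cS=\sum_m\cS_m$.

\begin{lemma}\label{ops}
Let $R,R'$ be self-adjoint and of trace class.
\begin{itemize}
\item[(i)] $\|\cS_m(R,R')\|_1\le\|R\|_1\|R'\|_1$. If $R,R'\ge0$, then $0\le\tr\cS_m(R,R')\le\mathfrak b(R,R')$.
\item[(ii)] If $R\ge0$, then $\pm\cS_m(R,R')\le\|R'\|\,\Pi\varrho\Pi$.
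\item[(iii)] $\|\cS(R,R')-\Pi\varrho\varrho'\Pi\|\le[R-f][R'-f']$ for all $f,f'$.
\end{itemize}
\end{lemma}

\begin{proof}
If $R=a\otimes\bar a$, then $\cS_m(R,R')=\chi^{-1}\Pi e^{i\kappa m\cdot X}aR'\bar ae^{-i\kappa m\cdot X}\Pi$, and $\|a\|_\infty^2\le\chi\|a\|^2$. Spectral decomposition gives (i) and (ii).

The compression vanishes for all other $m\in(\Z+\frac12)^d$, so we may sum over that lattice. By Poisson summation, $\cS(R,R')$ is the compression of
\[
g\mapsto\sum_{y\in(2\pi/\kappa)\Z^d}\pm\langle e_X,Re_{X+y}\rangle\langle e_X,R'e_{X+y}\rangle\,g(X+y),
\]
with the sign $+$ at $y=0$. Schur's test and Bessel's inequality bound the terms $y\ne0$ as claimed.
\end{proof}

\section{Graph estimates}

We prove the following bounds for trees with $\ell$ nodes, for each fixed $\ell$:
\begin{equation}\label{tree}
\|\cT[f]_B\|\prec K^{\ell+1}\eta^\ell\sigma_Bw_B\ \ \text{(unmarked)},\qquad\|\cT[f]\|\prec N(K\eta)^\ell\ \ \text{(marked)}.
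\end{equation}

\subsection{Trees after a gap}
\begin{proposition}\label{gap}
Let $f$ be real and $\cF_i$-measurable, with $\|f_B\|\le Kw_B$. Then \eqref{tree} holds simultaneously for all trees after $t_{i+1}$. For each such tree it also holds in every conditional $L^r$ norm, $r<\infty$, given $\cF_i$.
\end{proposition}

\begin{proof}
It suffices to bound the $2J$-th moments. Markov's inequality and a fine grid for the endpoints of the $J_\nd$ then give the simultaneous statement.

Given $\cF_i$, the phases $\phi_B(t_{i+1})$ have joint density $1+O(Ne^{-\nu\Delta})$ with respect to Haar measure. So we may take them uniform. They are independent of the later increments.

\emph{Time integrals.} Fix the leaf frequencies. Let $k_\nd$ be the frequency at the node $\nd$, and let $\Omega_\nd$ be the value of $\Omega$ there. After the phases at $t_{i+1}$ are factored out, the time integral is
\[
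\mathcal A=\int\prod_\nd e^{-i\Omega_\nd t_\nd}\mathbf 1_{J_\nd}(t_\nd)e^{i\Psi_\nd(t_\nd)}\prod_{\nd'\text{ child of }\nd}\mathbf 1_{t_{\nd'}<t_\nd}\ \prod_\nd dt_\nd .
\]
Each $\Psi_\nd$ is a Brownian motion of variance $O(\nu)$ per unit time.

Expand each $\mathbf 1_{J_\nd}e^{i\Psi_\nd}$, and each nonconstant ordering factor, in a Fourier series of period $2\Delta$. By It\^o integration by parts, the $l$-th coefficient is $\prec\langle l\rangle^{-1}$ in every $L^r$. Truncate at $|l|\le\lambda^{-A}$ with $A$ large. The $L^2$ tails then change $\mathcal A$ by at most $1$ in $L^{2J}$. The remaining integrals factorize, so
\[
\|\mathcal A\|_{L^{2J}}\le\int\prod_\nd(\nu+|\Omega_\nd-\alpha_\nd|)^{-1}\,\mathfrak m(d\alpha).
\]
The measure $\mathfrak m$ has mass $\prec1$ and does not depend on the frequencies. We fix the $\alpha_\nd$ from now on.

\emph{Pairings.} At each leaf, split $f$ into its high part and its individual low boxes. Call the leaves of the second kind \emph{frozen}. For a marked tree we bound the Hilbert--Schmidt norm, by putting a Dirac mass in frequency at the marked leaf. That leaf is also frozen. Let $m_l$ be the total variation of the Fourier transform at a frozen leaf. It is $1$ at a marked leaf, and at most $N^{-1/2}Kw_{B'}\le2K\nu^{1/2}\langle k_{B'}/\rho\rangle^{-D}$ for a low box $B'$. Let $g$ be the number of unfrozen leaves.

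The $2J$-th moment involves $2J$ copies of the tree. We reverse the frequencies in the conjugated copies. The average over the phases vanishes unless the $2Jg$ unfrozen leaves can be paired into opposite boxes. Fix such a pairing. For each assignment of boxes, Young's inequality bounds the contribution of one copy by a constant times
\begin{equation}\label{young}
\lambda^\ell N^{1/2}(KN^{-1/2})^g\prod_lm_l\prod_\nd\frac{|s_{k_\nd}|+\rho}{\nu+|\Omega_\nd-\alpha_\nd|}.
\end{equation}
Here the frequencies are sums of box centers, and each root frequency is within $O(\rho)$ of $\pm k_B$.

\emph{Counting.} Each frequency is a constant plus an integer linear form in the $Jg$ pair variables. Let $r$ be the rank of the root forms. List all nodes, parents before children. Call a node \emph{free} if the form of its first child is not in the rational span of the root forms and the forms of the children of earlier nodes. There are exactly $Jg-r$ free nodes.

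At a node that is not free, the children's frequencies take $O(1)$ values once the earlier ones are fixed. Its factor in \eqref{young} is $O(\nu^{-1})$. At a free node, the sum over the first child is $\prec N$ by \eqref{count}. At a root both bounds improve by the factor $\sigma_B$. The moment is therefore
\[
\prec\Big(K^g\eta^\ell\sigma_B\prod_lm_l\nu^{-1/2}\Big)^{2J}(N\nu)^{J-r}.
\]

Join two copies by an edge for each pair they share. The root forms are the rows of the signed incidence matrix of this graph. So $2J-r$ is its number of components, and $r\ge J$ if no copy is isolated. An isolated copy forces $k_B$ to be within $O(\rho)$ of the sum of the frozen frequencies, and then the $L^{2J}$ norm loses at most $(N\nu)^{1/2}$. We sum over the frozen low boxes, using $\langle\cdot\rangle^{-D}*\langle\cdot\rangle^{-D}\lesssim\langle\cdot\rangle^{-D}$. This gives the factor $w_B$ in the unmarked case. In the marked case each output box contributes $\prec N^{1/2}(K\eta)^\ell$. Square summation over $B$ and integration in the marked frequency finish the proof.
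\end{proof}

\subsection{Removing the gap}
\begin{proposition}\label{nogap}
W.o.p.\ the following holds for every admissible $j$. The bounds \eqref{tree} hold with $f=b_j$ for all trees after $t_j$. For a constant $C_1$ and all $\ell$ at once, these trees satisfy
\begin{equation}\label{all}
\|\cT[b_j]\|\le\lambda^{-C_1}\eta^{\ell/2}.
\end{equation}
In particular, \eqref{picard} converges absolutely and the solution exists on $I_j$.
\end{proposition}

\begin{proof}
We first show that \eqref{tree} for $\ell\le\ell_0$ implies \eqref{all}, if $\ell_0$ is a large constant. These short trees have norm at most $N^2\eta^{3\ell/4}$, and $\|b_j\|\le N^2$.

Given any tree, repeatedly select a lowest node whose remaining subtree has at least $\ell_0$ nodes, and delete that subtree. Close the set of selected nodes, together with any marked leaf, under lowest common ancestors. This gives $O(1+\ell/\ell_0)$ separating nodes. Each component of the other nodes has fewer than $\ell_0$ nodes. At most one separating node or marked leaf hangs directly below it.

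Fix the times of the separating nodes. Each component is then a marked or unmarked tree, possibly with shorter intervals. Each separating node costs $\lambda\Delta$. Multiplying the norms gives $\lambda^{-C_1(1+\ell/\ell_0)}\eta^{3\ell/4}$, with $C_1$ independent of $\ell_0$. This yields \eqref{all}.

We now argue by induction on $j$. We work on the single event where Proposition \ref{gap} holds, up to a large fixed order, for all $b_i$ with $i$ admissible. For $j\le0$ every nonzero tree follows a gap. For $j>0$, insert \eqref{picard} on $I_{j-1}$ at the unmarked leaves:
\begin{equation}\label{rebase}
\cT[b_j]=\cT[b_{j-1}]+\sum_{\cT'}\cT'[b_{j-1}].
\end{equation}
The first term follows a gap. Each $\cT'$ lies after $t_{j-1}$ and has more nodes than $\cT$. At most $4^{\ell'}$ of them have $\ell'$ nodes. By \eqref{all} at $j-1$, those with $\ell'\ge\ell_1$ sum to $O(\lambda^{-C_1}\eta^{\ell_1/2})$.

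Apply \eqref{rebase} again to the other $\cT'$. The number of nodes increases each time, so the process ends within $\ell_1$ rounds. It writes $\cT[b_j]$ as a bounded number of trees that follow a gap and have between $\ell$ and $\ell_1$ nodes, plus $O(\lambda^{-C_1}\eta^{\ell_1/2})$. For $\ell_1$ large this gives \eqref{tree}, with constants independent of $j$.
\end{proof}

For a low box $\sigma_B\le\kappa\eta^{3/2}$. Summing \eqref{picard} over $O(\eta^{-2})$ steps gives $\|b_B(t)\|\prec K+K^3\eta^{1/2}w_B$. So w.o.p., for $t\le t_{j+1}$ with $j$ admissible,
\begin{equation}\label{low}
\frac1{N\nu}\sum_{B\text{ low}}\|b_B(t)\|^2\le K^7\eta,
\end{equation}
and the low boxes never violate admissibility. From now on we include \eqref{low} for $t\le t_j$ in the definition of an admissible index. W.o.p.\ this changes nothing.

\section{Leading diagrams and moment bounds}

Put $R_B(\tau)=a_B\otimes\bar a_B$ at time $\tau/\epsilon$ if $B$ is high, and $R_B=0$ if $B$ is low. For $\varphi:\Z^d\to[-2,2]$ supported in $[-3L,3L]^d$, put
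\[
R_B^\varphi=\frac1{|Q|}\sum_h\varphi(h)R_{B+h},\qquad\bar\varphi=\frac1{|Q|}\sum_h\varphi(h).
\]
We write $\bar R_B$ when $\varphi=\mathbf 1_Q$, and $R_k^\varphi=R^\varphi_{B(k)}$. For $k$ at a fixed distance from $0$, we have $\bar\varrho_k=n_\lambda(\cdot,\cdot,k)$ when $\lambda$ is small.

\subsection{The equation of one box}
The kernels
\[
g(k,p)=4\pi s_k^2\delta_\nu(\Omega),\qquad l(k,p)=\frac{4s_ks_q}{3\nu+i\Omega}
\]
are $O(\Lambda)$, and their gradients are $O(\Lambda/\nu)$. In sums over $B_1$ and $m$, the box $B_2$ is defined by $k_{B_1}+k_{B_2}=k_B+\rho m$. Set
\begin{gather*}
\Gamma_B=\frac1N\sum_{B_1}l(k_B,k_{B_1})\varrho_{B_1},\qquad
\cG_B=\frac1N\sum_{B_1,m}g(k_B,k_{B_1})\cS_m(R_{B_1},R_{B_2}),\\
\mathfrak h_B=\frac1N\sum_{B_1,m}\Lambda(k_B,k_{B_1})\mathfrak b(R_{B_1},R_{B_2}).
\end{gather*}
Then $\tr\cG_B\lesssim\mathfrak h_B$. Let $V_B(\tau)$ be translation by $\tau v(k_B)$, and write $R^\sharp(\tau)=V_B(-\tau)R(\tau)V_B(\tau)$.

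We use the Burkholder--Rosenthal inequality \cite{P}. For martingale differences $Y_j$ in a Hilbert space and $r\ge2$, it bounds the $L^r$ norm of the maximal partial sum by $C_r$ times the $L^r$ norm of $(\sum\E_{j-1}\|Y_j\|^2)^{1/2}+\max\|Y_j\|$.

\begin{proposition}\label{box}
W.o.p., for high $B$ and $\tau\le\epsilon t_{j+1}$ with $j$ admissible,
\begin{equation}\label{one}
R_B^\sharp(\tau)=R_B(0)+\int_0^\tau\big(\cG_B-\Pi\Gamma_BR_B-R_B\bar\Gamma_B\Pi\big)^\sharp d\sigma+M_B(\tau)+O(K^C\eta)
\end{equation}
in the norm $\|\cdot\|_*$. Set $M_B=0$ for low $B$. For each deterministic $\varphi$,
\begin{equation}\label{mart}
\|M_B^\varphi(\tau)\|_*\prec K^C\eta^{1/2},\qquad|\tr M_B(\tau)|^2\prec1+\int_0^\tau(1+\tr R_B)(1+\mathfrak h_B)\,d\sigma .
\end{equation}
\end{proposition}

\begin{proof}
Write $f\odot f'=f_B\otimes\bar f'_B+f'_B\otimes\bar f_B$ and $\xi_j(f)=\int_{I_j}\cN_t(f,f)dt$. Apply \eqref{picard} and \eqref{rebase}, and bound all trees with at least three nodes by Proposition \ref{nogap}. The increment of $b_B\otimes\bar b_B$ on $I_j$ is then $Y_j+Z_j+O(K^C\eta^3)$ in trace norm, where
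\begin{gather*}
Y_j=\xi_j(b_{j-1})\odot b_{j-1},\\
Z_j=\int_{I_j}\int_{t_{j-1}}^t\Big(2\cN_t\big(f,\cN_{t'}(f,f)\big)\odot f+\cN_t(f,f)\odot\cN_{t'}(f,f)\Big)dt'\,dt,
\end{gather*}
and $f=b_{j-2}$. We set $Y_j=0$ if $j-1$ is not admissible, and $Z_j=0$ if $j-2$ is not.

Both terms are built from trees that follow a gap. In every $L^r$ they have size $K^C\eta$ and $K^C\eta^2$ respectively. Along each residue class modulo $3$, the terms $Z_j-\E[Z_j|\cF_{j-2}]$ are martingale differences. So their sum is $O(K^C\eta)$. The term $Z_0$ and an incomplete last step have at most the same size.

We compute $\E[Z_j|\cF_{j-2}]$ for $j\ge1$. Up to errors smaller than any power of $\lambda$, the phases at $t_{j-1}$ are uniform, so boxes must again be paired. Put $r=t-t'$. The later increments contribute $e^{-c\nu r}$, where $c$ is a positive integer because a node involves an odd number of phases. We have $c=3$ unless two of its three boxes are equal or opposite. Since $t-t_{j-1}\ge\Delta$, we may integrate $r$ over $(0,\infty)$. The errors listed next are per unit of kinetic time.

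\emph{The loss term.} Let $B_1$ be the box of the outer leaf. In the main pairings the two inner leaves lie in $B$ and $-B_1$, in either order. The $r$-integral gives the symbol $-4s_ks_q/(c\nu+i\Omega)$, at frequencies within $O(\rho)$ of $(k_B,k_{B_1})$. By Young's inequality and \eqref{count}, freezing it at the centers costs $K^C\rho/\nu$.

Only $O(1)$ boxes $B_1$ allow $c\ne3$ or a coincidence of two pairings. The high ones cost $K^C/(N\nu)$. All low $B_1$ together cost $K^C\eta$, by \eqref{low}. In the remaining pairing the inner leaves are opposite. Then $|s_q|\lesssim\rho$, and the cost is $K^C\rho/\nu$. Since $|u_{B_1}(x)|^2=N^{-1}\varrho_{B_1}(\epsilon x)$, what remains is $-\Pi\Gamma_BR_B$ and its adjoint.

\emph{The gain term.} The two leaves of one node cannot be opposite, because $B$ is high. So both nodes have the same boxes $B_1,B_2$, in either order. The envelope of $(u_{B_1}u_{B_2})_B$ is
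\[
(N\chi)^{-1/2}\Pi\big(e^{i\kappa m\cdot X}a_{B_1}a_{B_2}\big).
\]
The $r$-integral and its conjugate sum to $2\pi\delta_\nu(\Omega)$. This gives $\cG_B$, with the same errors as above. For the low boxes we use that at least one of $w_{B_1},w_{B_2}$ is $O(1)$.

In these computations the field is $e^{it\omega}b_{j-2}$. Replacing it by $e^{it\omega}b(t)$ costs $K^C\eta$. On envelopes, $e^{it\omega}$ is a scalar phase times $V_B(\epsilon t)$, up to $O(t\rho^2)=O(\epsilon\kappa^2)$. This proves \eqref{one} with $M_B=\sum Y_j$.

\emph{The martingale.} Each term of $Y_j$ has three phases. So $\E[Y_j|\cF_{j-1}]$ is negligible, and we apply the martingale inequality to even and odd $j$ separately. Write $\xi=\xi_j(b_{j-1})$.

For high $B\ne B'$, consider a term of $\E[\xi_B\otimes\bar\xi_{B'}|\cF_{j-1}]$ that survives the phase average. One leaf of the first factor must lie in $B$ or $-B'$, since otherwise its two leaves would be opposite. The symmetric statement holds for the second factor. So there are $O(1)$ such terms. By Young's inequality and \eqref{low}, each has trace norm at most $(\lambda\Delta)^2K^C\nu\eta$, which is $O(K^C\eta^3)$.

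The terms $B=B'$ are $O(K^C\eta^2)$ and form a fraction $O(L^{-d})$ of all pairs. So the conditional variance of $Y_j^\varphi$ is $O(K^C\eta^3)$. Summation over $j$ proves the first bound in \eqref{mart}.

The gain computation, with $r$ integrated only up to $t-t_j$, gives $\E[\|\xi_B\|^2|\cF_{j-1}]\prec\epsilon\Delta(1+\mathfrak h_B)$. Also $|\tr Y_j|\le2\|b_{j-1,B}\|\|\xi_B\|$. Stop the martingale at each dyadic level of its predictable variance. The martingale inequality then gives the second bound.
\end{proof}

\subsection{The effective equation}
For $k\in\T^d$ define
\[
\Gamma_k=\int l(k,p)\bar\varrho_p\,dp,\qquad\cG_k=\int g(k,p)\cS(\bar R_p,\bar R_q)\,dp .
\]
Let $P_k(\tau,\sigma)$ be the propagator of $\partial_\tau a=-v(k)\cdot\nabla a-\Pi\Gamma_ka$ on $H$.

The initial boxes are independent apart from the symmetry $B\leftrightarrow-B$. The low boxes make up a fraction $O(\eta^{d/2})$ of any window. Hence w.o.p.
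\begin{equation}\label{init}
\|R_k^\varphi(0)-\bar\varphi\,\Pi n_0(\cdot,k)\Pi\|\le K^C\eta^{1/2},\qquad\tr\bar R_k(0)\lesssim\chi .
\end{equation}

\begin{proposition}\label{eff}
Fix $A\ge1$. W.o.p.\ the following holds for every $\tau_1\le T$. Suppose that $u$ exists on $[0,\tau_1/\epsilon]$ and
\begin{equation}\label{boot}
[\bar R_k(\tau)]\le AW(k)\qquad\text{for all }k\text{ and all }\tau\le\tau_1 .
\end{equation}
Then every $j$ with $\epsilon t_j\le\tau_1$ is admissible. For $\sigma\le\tau\le\tau_1$ we have $\|P_k(\tau,\sigma)\|^2\le e^{C_0A(\tau-\sigma)}$ and $\tr\bar R_k\lesssim\chi W(k)$. In operator norm,
\begin{equation}\label{effeq}
\begin{split}
\bar R_k(\tau)={}&P_k(\tau,0)\Pi n_0(\cdot,k)\Pi P_k(\tau,0)^*\\
&+\int_0^\tau P_k(\tau,\sigma)\cG_k(\sigma)P_k(\tau,\sigma)^*d\sigma+O(\eta^{1/4}),
\end{split}
\end{equation}
and
\begin{equation}\label{apr}
\|\bar R_k(\tau)\|\le e^{C_0A\tau}\big(\|n_0\|_\infty+C_0A^2\tau W(k)^{1/4}\big)+O(\eta^{1/4}).
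\end{equation}
The constant $C_0$ does not depend on $A$.
\end{proposition}

By Proposition \ref{nogap}, the solution therefore cannot blow up while \eqref{boot} holds.

\begin{proof}
Let $j$ be admissible, and work up to the time $\min(\tau_1,\epsilon t_{j+1})$. We prove all the estimates on this interval, together with $\|b_B\|\prec\chi$ for high $B$. Since $\chi\lesssim K^{1/2}$, induction on $j$ then gives the proposition.

\emph{Step 1: averaging over a window.} By \eqref{boot}, $0\le\bar\varrho_p\le AW(p)$. So Lemma \ref{geo}(b) gives
\[
2\operatorname{Re}\Gamma_k=8\pi\sgn(s_k)\int s_q\bar\varrho_p\,d\mu^\nu_k\ge-C_0A,
\]
which bounds $P_k$.

Moving frequencies by $O(L\rho)$ changes $g$ and $l$ by $O(\kappa\eta\Lambda)$, and changes $V_B$ by $O(\kappa^2\eta)$. In particular $\Gamma_B=\Gamma_k+O(K^C\eta)$ when $|k-k_B|\lesssim L\rho$. Average \eqref{one} against $\varphi$ and use \eqref{mart}. We find that $R_k^\varphi$ satisfies \eqref{one} with velocity $v(k)$, coefficient $\Gamma_k$, no martingale, error $O(K^C\eta^{1/2})$, and source
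\[
\cG_k^\varphi=\frac1N\sum_{B_1,m}g(k,k_{B_1})\cS_m(R_{B_1},R^\varphi_{B_2}),\qquad B=B(k).
\]
By \eqref{init} and Duhamel's formula,
\begin{equation}\label{duh}
R_k^\varphi(\tau)=\bar\varphi\,P_k\Pi n_0\Pi P_k^*+\int_0^\tau P_k\cG_k^\varphi P_k^*\,d\sigma+O(K^C\eta^{1/2}).
\end{equation}

\emph{Step 2: linear bounds.} Let $\tilde W=\min(W,\log^2\lambda)$. Both $\tilde W$ and $g(k,\cdot)$ change by a bounded factor under shifts of size $O(L\rho)$. In a sum of nonnegative terms against these weights, we may thus replace $\varrho_{B_1}$ by its window average at the cost of a constant. With $y=\sup_k\|R_k^\varphi\|/\tilde W(k)$, Lemmas \ref{ops}(ii) and \ref{geo}(b) give
\[
\|\cG_k^\varphi\|\lesssim y\,\sup_X\int\bar\varrho_p(X)\tilde W(q)\,d\mu_k^\nu\lesssim y\,\tilde W(k).
\]
Gronwall's inequality yields
\begin{equation}\label{unif}
\|R_k^\varphi\|\lesssim\big(|\bar\varphi|+K^C\eta^{1/2}\big)\tilde W(k).
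\end{equation}
In the same way, Lemma \ref{ops}(i) and \eqref{unif} give
\[
\tr\cG_k^{\mathbf 1_Q}\lesssim\int(\tr\bar R_p)\tilde W(q)\,d\mu_k^\nu .
\]
Take the trace in the averaged equation and apply Gronwall again. This gives $\tr\bar R_k\lesssim\chi\tilde W(k)$.

The difference of two windows shifted by at most $2L$ boxes in each coordinate corresponds to a $\varphi$ with $\bar\varphi=0$. So \eqref{unif} shows that $\bar R$ changes by $O(K^C\eta^{1/2})$ under such shifts. In $\cG_k^{\mathbf 1_Q}$, replace $B_1$ by $B_1+h$ and average over $h\in Q$. Lemma \ref{ops}(ii) then gives $\cG_k^{\mathbf 1_Q}=\cG_k+O(K^C\eta^{1/2})$, which proves \eqref{effeq}. The bound \eqref{apr} follows from $\|\cS(R,R')\|\le2[R][R']$ and Lemma \ref{geo}(b).

\emph{Step 3: single boxes.} We claim that on every translate $Q'$ of $Q$,
\begin{equation}\label{hl2}
\avg_{B\in Q'}\mathfrak h_B^2\prec\chi^2 .
\end{equation}
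By \eqref{count}, $\mathfrak h_B$ is bounded on $Q'$ by a combination of the functions
\[
B\mapsto\avg_{h\in Q}\mathfrak b(R_{B_1+h},R_{B_2-h}),\qquad B_1,m\text{ fixed},
\]
whose coefficients are nonnegative and have sum $\prec1$. Write $R_{B_1+h}=\bar R_{B_1}+D_h$. By Step 2, $\bar R_{B_1}$ contributes at most $\|\bar R_{B_1}\|\tr\bar R_{B_2}\prec\chi$.

The contribution of $D_h$ is a convolution. By Plancherel's theorem on $\Z^d$, its mean square over $Q'$ is at most
\[
K^C\sup_{y\in\T^d}\Big\|\avg_{h\in Q}e^{iy\cdot h}D_h\Big\|_2^2 .
\]
The operator inside has the form $R^{\varphi}_{B_1}+iR^{\varphi'}_{B_1}$ with $\bar\varphi=\bar\varphi'=0$. Apply \eqref{unif} on a fine grid of $y$, and use $\|R\|_2^2\le\|R\|\|R\|_1$. The last display is then $O(K^C\eta^{1/2})$. This proves \eqref{hl2}.

Let $\mathcal I_B=1+\sup_\tau\tr R_B$ and $\mathcal H_B=1+\int\mathfrak h_B\,d\tau$. Take the trace in \eqref{one}. By \eqref{mart} and Gronwall's inequality,
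\[
\mathcal I_B\prec\chi+\mathcal H_B+(\mathcal I_B\mathcal H_B)^{1/2},\qquad\text{hence}\qquad\mathcal I_B\prec\chi+\mathcal H_B .
\]
With \eqref{hl2} this gives $\avg_{Q'}\mathcal I_B^2\prec\chi^2$. Now $\mathfrak b(R_{B_1},R_{B_2})\le\mathcal I_{B_1}\mathcal I_{B_2}$. So Cauchy--Schwarz on each window gives $\mathfrak h_B\prec\chi^2$ for \emph{every} $B$. Therefore $\mathcal I_B\prec\chi^2$, as required.
\end{proof}

\section{The proof of the main theorems}

We first return to the Wigner distribution.

\begin{lemma}\label{wlem}
Fix $A$, $\varsigma>0$ and a Schwartz function $G$. W.o.p., as long as \eqref{boot} holds, $\epsilon^d\|u\|^2\lesssim1$ and
\[
\Big|\langle\mathcal W_\epsilon(\tau),G\rangle-\iint\bar\varrho_k(\tau,X)G(X,k)\,dX\,dk\Big|\le\varsigma .
\]
\end{lemma}

\begin{proof}
The high boxes contribute $\iint\bar\varrho_k=\chi^{-1}\int\tr\bar R_k\,dk\lesssim1$ to $\epsilon^d\|u\|^2$. The low ones contribute $o(1)$, by \eqref{low}. Also \eqref{wig} is at most $\epsilon^d\|u\|^2\int\sup_k|\hat G|\,d\xi$. So we may discard the low boxes and assume that $\hat G$ has compact support.

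Split both factors in \eqref{wig} into boxes $B,B'$. The terms $B=B'$ sum to
\[
\frac1N\sum_B\int\varrho_B(X)G(X,k_B)\,dX+o(1)=\iint\bar\varrho_kG+o(1).
\]
In the other terms $|k_B-k_{B'}|\lesssim\rho$. For $t\in I_j$, replace $b(t)$ by $b_{j-1}$, at a cost $K^C\eta$. We get a sum of $O(N)$ nontrivial characters $e^{i(\phi_B(t)-\phi_{B'}(t))}$, with $\cF_{j-1}$-measurable coefficients of size $O(K^2/N)$.

A product of $2J$ such characters has zero Haar mean unless each shares a phase with another. This leaves $O(N^J)$ products, so the sum is $\prec K^2N^{-1/2}$. A fine time grid and the H\"older continuity of Brownian motion make this uniform in $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $A=\|n\|_\infty+2$, with the norm taken on $[0,T]$, and put
\[
\mathcal E(\tau)=\sup_{k\notin\mathbf S}\frac{[\bar R_k(\tau)-n(\tau,\cdot,k)]}{W(k)} .
\]
This function is continuous, because $W\to\infty$ at $\mathbf S$. By \eqref{init} and $\kappa\to\infty$, we have $\mathcal E(0)=o(1)$.

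Fix a large $W_0$, and work as long as $\mathcal E\le W_0^{-1/2}$. Then \eqref{boot} holds, and $|\bar\varrho_p-n_p|\le\mathcal EW(p)$. Constants below do not depend on $W_0$, and $o(1)$ refers to $\lambda\to0$ with $W_0$ fixed. By \eqref{apr}, frequencies with $W(k)>W_0$ contribute $O(W_0^{-3/4})$ to $\mathcal E$. So let $W(k)\le W_0$.

\emph{The size of $\Gamma_k$.} For $\theta=0$, $\Gamma_k$ is bounded. For $\theta>0$ we use
\[
\frac1{3\nu+i\Omega}=\frac1{3+i\Omega}+\int_\nu^1\frac1h\psi\Big(\frac\Omega h\Big)\frac{dh}h,\qquad\psi(y)=\frac3{(3+iy)^2},\qquad\int\psi=0 .
\]
By Lemma \ref{geo}(c), the part of $\Gamma_k$ that comes from $n$ is $o(|\log\lambda|)$. By Lemma \ref{geo}(b), the part that comes from $\bar\varrho-n$ is $O(\mathcal EW_0^{1/4}|\log\lambda|)$. In either case
\begin{equation}\label{gam}
\|\Gamma_k\|_\infty\le\big(CW_0^{-1/4}+o(1)\big)|\log\lambda| .
\end{equation}

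\emph{Localization on characteristics.} Fix $X$ and $\tau$. Put $f_\sigma=P_k(\tau,\sigma)^*e_X$ and $X_\sigma=X-(\tau-\sigma)v(k)$. In the frame moving with $X_\sigma$ we have $\partial_\sigma f=\Pi\bar\Gamma_kf$.

In each variable, $\Pi$ is a combination of two modulated Hilbert transforms. The Hilbert transform is bounded on $L^2(|y|^{1/2}dy)$ \cite{HMW}. So for each coordinate $i$,
\[
\big\||Y^i-X^i_\sigma|^{1/4}f_\sigma(Y)\big\|_{L^2(dY)}\le C\kappa^{-1/4}\exp\Big(CT\sup_\sigma\|\Gamma_k\|_\infty\Big).
\]
Since $\kappa\asymp\lambda^{-\gamma}$ with $\gamma>0$, \eqref{gam} makes this $o(1)$ when $W_0$ is large. Hence, uniformly over any bounded, uniformly equicontinuous family of functions $\zeta$,
\begin{equation}\label{loc}
\|(\zeta-\zeta(X_\sigma))f_\sigma\|=o(1).
\end{equation}

\emph{Comparison.} Let $m(\sigma)=n(\sigma,X_\sigma,k)$. Then $m'=Q^+[n]-Q^-[n]m$ along the characteristic. With $P_k=P_k(\tau,\sigma)$ we have
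\[
\partial_\sigma(mP_kP_k^*)=P_k\big(m'+2m\,\Pi\operatorname{Re}\Gamma_k\big)P_k^* .
\]
Integrate this identity and subtract it from \eqref{effeq}. We obtain
\begin{align*}
(\bar R_k(\tau)-m(\tau))e_X={}&P_k(\tau,0)\Pi\big(n_0(\cdot,k)-m(0)\big)f_0\\
&+\int_0^\tau P_k(\tau,\sigma)\big(\cG_k-m'-2m\,\Pi\operatorname{Re}\Gamma_k\big)f_\sigma\,d\sigma+o(1).
\end{align*}
Lemmas \ref{ops}(iii) and \ref{geo} give
\[
\|\cG_k-\Pi Q^+[n]\Pi\|+\|2\operatorname{Re}\Gamma_k-Q^-[n]\|_\infty\le C\mathcal EW(k)^{1/4}+o(1).
\]
Apply \eqref{loc} to $n_0$ and to $Q^\pm[n]$. Altogether,
\[
\mathcal E(\tau)\le CW_0^{-3/4}+o(1)+C\int_0^\tau\mathcal E(\sigma)\,d\sigma .
\]
So $\mathcal E\le C'W_0^{-3/4}$ for small $\lambda$. For large $W_0$ this improves the assumption $\mathcal E\le W_0^{-1/2}$. Hence the solution exists, and the bound holds, on all of $[0,T]$.

As $W_0$ is arbitrary, this proves the claim for $n_\lambda$. Since $W$ is integrable, Lemma \ref{wlem} gives the claim for $\mathcal W_\epsilon$.
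\end{proof}

\begin{proof}[Proof of Theorem \ref{fail}]
Take $A=\|n_0\|_\infty+2$. By \eqref{init}, \eqref{apr} and continuity, \eqref{boot} holds w.o.p.\ on a fixed interval $[0,T_0]$. So Lemma \ref{wlem} applies there.

By \eqref{init}, $\bar\varrho_k(0)=|e_0|^2*n_0(\cdot,k)+o(1)$, and $|e_0|^2\to\Phi$ in $L^1$. This gives (i). At every time, $\bar\varrho_k$ is an average of functions $\chi^{-1}|a|^2$ with $a\in H$. Its spectrum therefore lies in $[-\kappa,\kappa]^d$. This gives (ii).

For (iii), choose $y$ with $\sin^2y=(\sqrt2-1)/2$, and put
\[
k_0=(\pi/2,0,\dots,0),\qquad p_0=(\pi/4,y,0,\dots,0),\qquad q_0=k_0-p_0 .
\]
Then $k_0\notin\mathbf S$, $\Omega(k_0,p_0)=0$ and $\partial_{p^2}\Omega(k_0,p_0)\ne0$. Let $\beta\ge0$ be a smooth even function on $\T^d$ that is positive at $p_0$ and $q_0$ and vanishes near $k_0$. Then $Q^+[\beta]>0$ near $k_0$.

Take $n_0=e^{-|X|^2}\beta(k)$, so that $\tilde n_0=a(X)\beta(k)$. Here $\hat a$ is positive on $(-\kappa_0,\kappa_0)^d$ and zero elsewhere. Uniformly in $X$ and in $k$ near $k_0$, equation \eqref{WKE} gives
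\[
\tilde n(\tau,X,k)=\tau\,a(X)^2Q^+[\beta](k)+o(\tau).
\]
The Fourier transform of $a^2$ is positive on $(-2\kappa_0,2\kappa_0)^d$. Choose a nonzero even $\hat g\ge0$ supported in this cube and outside $[-\kappa_0,\kappa_0]^d$. Choose a nonzero $\psi\ge0$ supported near $k_0$. Then $G=g\psi$ satisfies (iii).
\end{proof}

\end{document}
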